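\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title{Rationality of the Moduli Space of Abelian Fourfolds in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the coarse moduli space $A_4$ of principally polarized abelian varieties of dimension four. Over the complex numbers it has been known to be unirational since 1983, and its rationality is a long-standing question. We prove that $A_4$ is rational over every field of characteristic $2$. More precisely, $A_4\otimes\F$ is birational to the quotient of the space of quadratic forms in four variables by the finite group $\GL_4(\F)$. The birational map is given by explicit products of theta constants. Along the way, we obtain a short formula for the Schottky form modulo $2$.
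\end{abstract}

\section{Introduction}

Let $k$ be a field, and let $A_g\otimes k$ denote the coarse moduli space of principally polarized abelian varieties of dimension $g$ over $k$. It is a variety of dimension $g(g+1)/2$. For $k=\C$ it is rational when $g\le 3$, by work of Igusa \cite{Igu60} and Katsylo \cite{Kat96}. It is unirational when $g=4$ by Clemens \cite{Cle83}, and when $g=5$ by Donagi \cite{Don84}. It is not unirational when $g\ge 6$ (see \cite{Mum83} and \cite{DSS21}). These results leave open whether $A_4$ and $A_5$ are rational; see \cite{Gru09} for a survey. When $g \le 3$, a general point of $A_g$ is a Jacobian, and the question becomes one about invariants of binary or ternary forms. This is no longer so when $g=4$. To our knowledge, $A_4\otimes k$ has not been shown to be rational for any field $k$.

We settle the question for $g=4$ in characteristic $2$.

\begin{theorem}\label{main}
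The variety $A_4\otimes\F$ is rational over $\F$. Hence $A_4\otimes k$ is rational over $k$ for every field $k$ of characteristic $2$.
\end{theorem}

This will follow from a description of the function field.

\begin{theorem}\label{field}
Let $\sum_{1\le i\le j\le 4}x_{ij}X_iX_j$ be the generic quadratic form in four variables, and let $\GL_4(\F)$ act on $\F(x_{ij})$ by linear substitution in $X_1,\dots,X_4$. Then the function field of $A_4\otimes\F$ is isomorphic to $\F(x_{ij})^{\GL_4(\F)}$.
\end{theorem}

\begin{remark}
The method is special to the prime $2$. It does not decide the rationality of $A_4$ in any other characteristic, nor that of $A_5$.
\end{remark}

The proof of Theorem \ref{field} runs as follows. Fifteen of the sixteen second order theta constants of genus $4$ have even Fourier coefficients. We halve them and reduce modulo $2$, which gives series $\theta_w$ indexed by the nonzero $w\in\F^4$. For a nonzero linear form $P$ on $\F^4$, let $N_P$ be the product of the eight $\theta_w$ with $w\cdot P=1$. Let $N_0$ be the reduction of the Schottky form. We show that Schottky's expression for his form degenerates modulo $2$ to an Artin--Schreier equation, whose right side is a quadratic function of $P$. From this we deduce that $P\mapsto N_P$ is itself a quadratic function. The resulting quadratic form $P\mapsto 1+N_P/N_0$ turns out to be the generic form of Theorem \ref{field}.

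\begin{remark}
Several of our tools come from earlier work. Theta coordinates in characteristic $2$ were used by Laszlo--Pauly \cite{LP02} and Gaudry--Lubicz \cite{GL09} to study Kummer surfaces. The successive approximation in \S\ref{proofgenerate} is the one that underlies Mestre's computation of canonical lifts by the arithmetic-geometric mean (see \cite{Car07}). Proposition \ref{level} is an analogue of Serre's theorem that modular forms for $\Gamma_0(p)$ are $p$-adic forms of level one \cite{Ser73}. The passage from the $\theta_w$ to the $N_P$ is a multiplicative version of the passage from vonorms to conorms in \cite{CS92}.
\end{remark}

The paper is organized in this way. Section \ref{background} describes the function field of $A_4\otimes\F$ by Fourier expansions and recalls two classical theorems on theta constants. Section \ref{relations} states the Artin--Schreier equation (Theorem \ref{AS}) and derives the linear relations among the $N_P$. Theorems \ref{main} and \ref{field} are proved in Section \ref{rationality}. The three arguments that require working modulo higher powers of $2$ are collected in Section \ref{technical}.

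\section{Modular functions modulo $2$}\label{background}

\subsection{Fourier Expansions}

Let $\mathbb{H}$ be the Siegel upper half space of degree $4$, let $\Gamma=\mathrm{Sp}_8(\Z)$, and put $e(z)=\exp(2\pi iz)$. A \emph{modular function} for a congruence subgroup of $\Gamma$ is an invariant meromorphic function on $\mathbb{H}$. Every such function is a quotient of two modular forms of the same weight.

For a domain $\Lambda$, let $\cR(\Lambda)$ be the ring of formal series
\[
\sum_T c(T)\,e(\tr T\tau),\qquad c(T)\in\Lambda .
\]
Here $T$ runs over the positive semidefinite symmetric matrices with entries in $2^{-m}\Z$, for some $m$ depending on the series. A series with constant term $1$ is invertible. We regard modular functions of $2$-power level as elements of $\Frac\cR(\C)$.

We use the following coordinates. For $n=(n_1,\dots,n_4)$ put $n_0=0$, and write
\[
n^t\tau n=\sum_{0\le i<j\le 4}\tau^{ij}(n_i-n_j)^2,\qquad q_{ij}=q_{ji}=e(\tau^{ij}).
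\]
Explicitly, $\tau^{ij}=-\tau_{ij}$ for $i\ge1$, and $\tau^{0j}=\sum_l\tau_{jl}$. Let $\ell_{ij}\in\Z^4$ be the vector with $\ell_{ij}\cdot n=n_i-n_j$. Then
\[
e(\tr T\tau)=\prod_{i<j} q_{ij}^{\,\ell_{ij}^tT\ell_{ij}}.
\]
Thus $\cR(\Lambda)$ is a subring of the domain $\bigcup_m\Lambda[[q_{ij}^{1/2^m}]]$. A modular form for $\Gamma$ involves only half-integral $T$, so it lies in the ring $\Lambda[[q]]$ of ordinary power series in the ten $q_{ij}$.

Let $\cK=\Frac\cR(\Z)$, and let $\cO\subset\cK$ be the localization of $\cR(\Z)$ at the prime ideal $(2)$. It is a discrete valuation ring with uniformizer $2$ and residue field $\Omega=\Frac\cR(\F)$. We write $\bar f\in\Omega$ for the reduction of $f\in\cO$. The substitution $\tau\mapsto2\tau$ defines an automorphism $\phi$ of $\cO$ which induces $z\mapsto z^2$ on $\Omega$. In particular, $\Omega$ is perfect. The group $\GL_4(\Z)$ acts on $\cO$ and on $\Omega$ by the substitutions $\tau\mapsto U^t\tau U$.

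\begin{lemma}\label{descent}
If $\mathcal{E}$ is a subfield of $\cK$, then $\C\mathcal{E}\cap\cK=\mathcal{E}$ inside $\Frac\cR(\C)$.
\end{lemma}

\begin{proof}
Let $(c_i)$ be a $\Q$-basis of $\C$. Clearing denominators and comparing Fourier coefficients shows that it is linearly independent over $\cK$. Suppose $z\in\cK$ satisfies $z\sum c_ib_i=\sum c_ia_i$, with $a_i,b_i\in\mathcal{E}$ and some $b_j\neq0$. Then $z=a_j/b_j$.
\end{proof}

Let $\cF\subset\cK$ be the field of quotients of modular forms for $\Gamma$ of equal weight with integer Fourier coefficients. Let $F\subset\Omega$ be the image of $\cF\cap\cO$.

\begin{proposition}\label{functionfield}
The field of modular functions for $\Gamma$ is $\C\cF$. The function field of $A_4\otimes\F$ is $F$, and $F\subset\Frac\F[[q]]$.
\end{proposition}

\begin{proof}
Let $\mathcal{B}$ be the graded ring of modular forms for $\Gamma$ with integer coefficients. By \cite[Chapter V, \S\S1--2]{FC90}, the ring $\mathcal{B}\otimes\C$ consists of all modular forms for $\Gamma$. Moreover, $\operatorname{Proj}\mathcal{B}$ contains the coarse moduli scheme over $\Z$ as an open subscheme which is dense in every fiber. Each graded piece of $\mathcal{B}/2\mathcal{B}$ injects into $\F[[q]]$. So the fiber at $2$ is integral, and its function field is $F\subset\Frac\F[[q]]$.

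Over the open locus where the automorphism group is $\{\pm1\}$, the moduli stack is a gerbe over its coarse space. There, forming the coarse space commutes with base change. This locus meets the fiber at $2$, because there is a curve of genus $4$ in characteristic $2$ with no nontrivial automorphisms \cite{Poo00}. Hence the fiber at $2$ is birational to $A_4\otimes\F$.
\end{proof}

\subsection{Theta Constants}

Let $V=\F^4$, and let $V^*$ be its dual. We lift elements of both to $\{0,1\}^4$ when necessary. For $a,w\in V$ and $b\in V^*$ with $a\cdot b=0$, put
\[
\vartheta_{a,b}=\sum_{\substack{n\in\Z^4\\ n\equiv a \bmod 2}}e\Big(\frac{n^t\tau n}{8}+\frac{n\cdot b}{4}\Big),
\qquad
\Theta_w=\phi(\vartheta_{w,0})=\sum_{\substack{n\in\Z^4\\ n\equiv w \bmod 2}}e\Big(\frac{n^t\tau n}{4}\Big).
\]
These series lie in $\cR(\Z)$. The change of variables $(n,n')\mapsto(\frac{n+n'}2,\frac{n-n'}2)$ gives the duplication formula
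\begin{equation}\label{duplication}
\vartheta_{a,b}^2=\sum_{w\in V}(-1)^{w\cdot b}\,\Theta_w\Theta_{w+a}.
\end{equation}
The vectors $n$ and $-n$ contribute the same term to $\Theta_w$, and no other vector does. So $\bar\Theta_0=1$, and for $w\neq0$ we can define
\[
y_w=\frac{\Theta_w}{2\Theta_0}\in\cO^\times,\qquad
\theta_w=\bar y_w=\sum_{\{n,-n\},\ n\equiv w}e\Big(\frac{n^t\tau n}{4}\Big)\in\Omega^\times .
\]
An element $U\in\GL_4(\Z)$ sends $y_w$ to $y_{Uw}$.

Recall that $\Gamma(2,4)$ consists of the matrices in $\Gamma$ that are congruent to the identity modulo $2$ and whose two off-diagonal blocks have diagonal entries divisible by $4$.

\begin{theorem}[\cite{Igu72}, \cite{Run93}, \cite{SM94}]\label{classical}
The $y_w$ are modular functions for $\Gamma(2,4)$, and they generate the field of all such functions over $\C$.
\end{theorem}

In other words, the map from $\Gamma(2,4)\backslash\mathbb{H}$ to $\mathbb{P}^{15}$ given by the $\Theta_w$ is generically injective. By Lemma \ref{descent}, it follows that
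\begin{equation}\label{inQy}
\cF\subset\Q(y_w: w\neq0).
\end{equation}

\subsection{The Schottky Form}

Let $P=(1,0,0,0)\in V^*$, and consider three products of eight theta constants:
\begin{equation}\label{ri}
r_1=\prod_{a\cdot P=0}\vartheta_{a,0},\qquad
r_2=\pm\prod_{a\cdot P=0}\vartheta_{a,P},\qquad
r_3=\pm\prod_{a\cdot P=1}\vartheta_{a,0}.
\end{equation}
In classical language, the characteristics that occur are three even cosets of a group of order $8$, represented by an azygetic triple.

\begin{theorem}[Schottky, Igusa \cite{Igu81}]\label{schottky}
For a suitable choice of the signs in \eqref{ri}, the function
\[
J=r_1^2+r_2^2+r_3^2-2r_1r_2-2r_1r_3-2r_2r_3
\]
is a cusp form of weight $8$ for the full group $\Gamma$.
\end{theorem}

The signs will play no role. The form $J$ is the \emph{Schottky form}, which defines the closure of the locus of Jacobians in $A_4\otimes\C$.

\section{Relations among theta constants modulo $2$}\label{relations}

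\subsection{An Artin--Schreier Equation}

For nonzero $P\in V^*$, put
\[
N_P=\prod_{w\cdot P=1}\theta_w,\qquad\text{and let}\qquad \Pi=\prod_{w\neq0}\theta_w .
\]
For every $P\in V^*$, put
\begin{equation}\label{ZP}
Z_P=\sum_{\{w,w'\}}(w\cdot P)(w'\cdot P)\Big(\frac{\theta_w\theta_{w'}}{\theta_{w+w'}}\Big)^2,
\end{equation}
where the sum runs over unordered pairs of distinct nonzero elements of $V$.

\begin{theorem}\label{AS}
The form $2^{-16}J$ has integer Fourier coefficients. Let $N_0$ be its reduction. Then for every $P\in V^*$,
\[
R_P^2+R_P=Z_P,\qquad\text{where}\quad R_P=\frac{N_P(N_P+N_0)}{\Pi}.
\]
\end{theorem}

\begin{proof}
See \S\ref{proofAS}.
\end{proof}

\subsection{Leading Terms}

To choose between the two roots of an Artin--Schreier equation, we need the leading terms of our series. Extend $w\in V$ to $\F^5$ by $w_0=0$. Identify $V^*$ with the set of subsets $P\subset\{0,\dots,4\}$ of even size, by $w\cdot P=\sum_{i\in P}w_i$. The standard basis of $V^*$ then consists of the sets $\{0,i\}$.

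Let $\mathfrak{m}$ be the maximal ideal of $\F[[q]]$, and let $M=\prod_{i<j}q_{ij}$. We write $f\doteq h$ if $f/h$ is a unit of $\F[[q]]$.

\begin{lemma}\label{leading}
The following hold.
\begin{enumerate}
\item[(a)] $N_{\{i,j\}}\doteq Mq_{ij}$, and $N_P\doteq M$ if $|P|=4$. Also $\Pi\doteq M^2$.
\item[(b)] $Z_P\in\F[[q]]$ for all $P$, and $Z_{\{0,1\}}\doteq q_{01}$.
\item[(c)] $N_0\doteq M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $n$ contributes the monomial $\prod q_{ij}^{(n_i-n_j)^2/4}$ to $\Theta_w$. The exponent of $q_{ij}$ lies in $\Z_{\ge0}$ if $w_i=w_j$, and in $\frac14+\Z_{\ge0}$ otherwise. For $w\neq0$, exactly one pair $\pm n$ makes all ten exponents minimal. Hence
\begin{equation}\label{ylead}
y_w=\epsilon_w\prod_{\substack{i<j\\ w_i\neq w_j}}q_{ij}^{1/4},\qquad
\epsilon_w\in\Z[[q]]\ \text{ with constant term }1 .
\end{equation}

(a) Let $P\ne0$. The number of $w$ with $w\cdot P=1$ and $w_i\neq w_j$ is $8$ if $P=\{i,j\}$, and $4$ otherwise. The number of all $w$ with $w_i\ne w_j$ is $8$. Now apply \eqref{ylead}.

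(b) By \eqref{ylead}, we have $(\theta_w\theta_{w'}/\theta_{w+w'})^2\doteq\prod q_{ij}$, where the product runs over the pairs $\{i,j\}$ with $w_i\neq w_j$ and $w_i'\neq w_j'$. This gives the first claim.

Suppose that $\{w,w'\}$ contributes to $Z_{\{0,1\}}$, so that $w_1=w_1'=1$. Then $q_{01}$ occurs in the product. If $w_l=w_l'$ for some $l\ge2$, then $q_{0l}$ or $q_{1l}$ occurs too. If $w_l\neq w_l'$ for all $l\ge2$, then the other factors are the $q_{lm}$ with $l,m\ge2$ and $w_l\neq w_m$. So the product equals $q_{01}$ for exactly one pair, namely $\{(1,0,0,0),(1,1,1,1)\}$.

(c) By Theorem \ref{AS} and (b), each $R_P$ is an element of $\Frac\F[[q]]$ which is integral over $\F[[q]]$. So $R_P\in\F[[q]]$. Taking $|P|=4$ shows that $N_0/M\in\F[[q]]$. Now take $P=\{0,1\}$. Then $R_P$ is a unit times $q_{01}(N_P+N_0)/M$. In particular $R_P+1$ is a unit, so $R_P\doteq Z_P\doteq q_{01}$. Thus $(N_P+N_0)/M$ is a unit. Since $N_P/M\in\mathfrak{m}$, so is $N_0/M$.
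\end{proof}

\subsection{Linear Relations}

Every function $V^*\to\Omega$ is given by a unique polynomial of degree at most one in each of the coordinates $P_1,\dots,P_4$. Call the function \emph{quadratic} if this polynomial has total degree at most $2$.

A function is quadratic if and only if its sum over every affine hyperplane of $V^*$ is zero. Indeed, a polynomial of degree at most $2$ sums to zero over $\F^3$. Conversely, the coefficient of a cubic monomial is the sum of the function over a coordinate hyperplane, and the coefficient of $P_1P_2P_3P_4$ is its sum over two parallel hyperplanes.

\begin{theorem}\label{quadratic}
The function $P\mapsto N_P$ on $V^*$ is quadratic.
\end{theorem}

\begin{proof}
Let $H\subset V^*$ be an affine hyperplane. Put
\[
\Sigma=\sum_{P\in H}N_P,\qquad c=\sum_{P\in H}R_P=\frac{\Sigma(\Sigma+N_0)}{\Pi}.
\]
By \eqref{ZP}, the function $P\mapsto Z_P$ is quadratic. So Theorem \ref{AS} gives $c^2+c=\sum_{P\in H}Z_P=0$.

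By Lemma \ref{leading}, the constant term of $N_P/M$ is $1+\binom{|P|}{2}$ modulo $2$. This is a quadratic function of $P$, so $\Sigma/M\in\mathfrak{m}$. It follows that $c\in\mathfrak{m}$, and hence that $c=0$. It also follows that $\Sigma+N_0\doteq M$ is nonzero. Therefore $\Sigma=0$.
\end{proof}

\begin{example}
We check one of these relations to first order. Modulo $\mathfrak{m}^2$, we have $\bar\epsilon_w\equiv1+q_{ij}$ if $w$ separates $\{i,j\}$ from the other three indices, and $\bar\epsilon_w\equiv1$ if $w$ separates one index from the other four. So $N_{\{0,j\}}/M\equiv q_{0j}$. If $P$ is the complement of $\{m\}$, then $N_P/M\equiv1+\sum_{j\neq m}q_{mj}$. For $H=\{P:0\in P\}$ we get
\[
\Sigma/M\equiv\sum_{j=1}^4q_{0j}+\sum_{m=1}^4\Big(1+\sum_{j\neq m}q_{mj}\Big)=0 .
\]
\end{example}

Summing over all of $V^*$ gives a formula for the Schottky form.

\begin{corollary}\label{schottkymod2}
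The reduction of $2^{-16}J$ modulo $2$ is $\sum_{P\neq0}\ \prod_{w\cdot P=1}\theta_w$.
\end{corollary}

The function $Q(P)=1+N_P/N_0$ is quadratic and vanishes at $P=0$. So there are unique $x_{ij}\in\Omega$ with
\[
Q(P)=\sum_{1\le i\le j\le4}x_{ij}P_iP_j\qquad\text{for all }P\in V^* .
\]
Let $L=\F(x_{ij})=\F(N_P/N_0:P\in V^*)$. For $0\le i<j\le 4$, put $t_{ij}=N_{\{i,j\}}/N_0$.

\begin{proposition}\label{coordinates}
We have $L=\F(t_{ij})$ and $\F[[t_{ij}]]=\F[[q]]$. In particular, the ten $x_{ij}$ are algebraically independent.
\end{proposition}

\begin{proof}
The ten subsets $\{i,j\}$ are the basis vectors of $V^*$ and their pairwise sums. The $x_{ij}$ are linear combinations of the values of $Q$ at these points, so $L=\F(t_{ij})$. By Lemma \ref{leading}, we have $t_{ij}\doteq q_{ij}$.
\end{proof}

The Artin--Schreier equation also lets us recover the theta constants from $Q$.

\begin{proposition}\label{recover}
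For every nonzero $w\in V$, we have $\theta_w^4\in L$.
\end{proposition}

\begin{proof}
Let $w,w'$ be distinct and nonzero. Counting the exponent of each theta constant gives
\begin{equation}\label{products}
\prod_{P:\ w\cdot P=1}N_P=\Pi^4\theta_w^4,\qquad
\prod_{P:\ w\cdot P=w'\cdot P=1}N_P=\Pi^2\Big(\frac{\theta_w\theta_{w'}}{\theta_{w+w'}}\Big)^2 .
\end{equation}
Take $P=\{0,1\}$. By the second formula, $C=\Pi^2Z_P$ is a form of degree $4$ in the $N_{P'}$, so $C/N_0^4\in L$. Theorem \ref{AS}, multiplied by $\Pi^2$, reads
\[
N_P^2(N_P+N_0)^2+\Pi\, N_P(N_P+N_0)=C .
\]
This is linear in $\Pi$, and $N_P(N_P+N_0)\neq0$ by Lemma \ref{leading}. Hence $\Pi/N_0^2\in L$. The left side of the first formula in \eqref{products} has eight factors, so dividing that formula by $N_0^8$ shows that $\theta_w^4\in L$.
\end{proof}

\section{Rationality}\label{rationality}

\subsection{The Function Field}

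Let $G=\GL_4(\F)$. An element $U\in\GL_4(\Z)$ fixes $N_0$, because $J$ is a modular form of even weight for $\Gamma$. It sends $N_P$ to $N_{U^{-t}P}$. So $\GL_4(\Z)$ acts on $L$ through its quotient $G$, by linear substitution in the generic form $Q$. This action of $G$ is faithful. To prove Theorem \ref{field}, we must show that $F=L^G$.

The reductions of the generators of a valued field need not generate its residue field, so \eqref{inQy} alone does not bound $F$. The two inclusions rest on the following two propositions, which are proved in \S\ref{proofgenerate} and \S\ref{prooflevel}. As usual, $\Gamma_0(4)$ consists of the matrices in $\Gamma$ whose lower left block is divisible by $4$.

\begin{proposition}\label{generate}
The field $F$ is contained in the perfect closure of $\F(\theta_w:w\neq0)$.
\end{proposition}

\begin{proposition}\label{level}
If $f\in\cO$ is a modular function for $\Gamma_0(4)$, then $\bar f\in F$.
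\end{proposition}

\begin{proof}[Proof of Theorem \ref{field}]
\emph{The inclusion $F\subset L^G$.} Let $z\in F$. By Propositions \ref{generate} and \ref{recover}, we have $z^{2^m}\in L$ for some $m\ge0$. Choose $m$ minimal. By Propositions \ref{functionfield} and \ref{coordinates}, the element $z$ lies in $\Frac\F[[t_{ij}]]$. If $m\ge1$, then all partial derivatives of $z^{2^m}$ with respect to the $t_{ij}$ vanish. So $z^{2^m}$ is a square in $L=\F(t_{ij})$, contrary to the choice of $m$. Hence $z\in L$. Since $\GL_4(\Z)$ fixes every element of $\cF$, we get $z\in L^G$.

\emph{The inclusion $L^G\subset F$.} Let $z\in L^G$. The trace from $L$ to $L^G$ is surjective, so $z=\sum_{g\in G}g(z')$ for some $z'\in L$. By Corollary \ref{schottkymod2}, we can write $z'=\alpha((N_P)_{P})/\beta((N_P)_{P})$. Here $\alpha$ and $\beta$ are polynomials over $\Z$ in fifteen variables, indexed by the nonzero $P$, and the denominator is nonzero. Put
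\[
Y_P=\prod_{w\cdot P=1}y_w,\qquad f=\sum_{g\in G}\frac{\alpha((Y_{gP})_P)}{\beta((Y_{gP})_P)} .
\]
Each denominator reduces to a $\GL_4(\Z)$-conjugate of $\beta((N_P)_P)$, so it is a unit of $\cO$. Thus $f\in\cO$ and $\bar f=z$. By Proposition \ref{level}, it remains to show that $f$ is invariant under $\Gamma_0(4)$.

By construction, $f$ is invariant under $\GL_4(\Z)$. By Theorem \ref{classical}, it is invariant under $\Gamma(2,4)$. By \eqref{ylead} and the count in the proof of Lemma \ref{leading}(a), each $Y_P$ lies in $\Z[[q]]$. So $f$ is invariant under the translations $\tau\mapsto\tau+S$, with $S$ integral and symmetric.

Now let $\gamma=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Gamma_0(4)$. Then $A$ is invertible modulo $2$. After multiplying $\gamma$ on the right by some $\diag(U,U^{-t})$, we may assume that $A\equiv D\equiv1\pmod 2$. Since $AB^t=BA^t$, the matrix $A^{-1}B$ is symmetric modulo $4$. After multiplying on the right by a translation, we may therefore also assume that $B\equiv0\pmod4$. Then $\gamma\in\Gamma(2,4)$. Hence $f$ is invariant under $\Gamma_0(4)$.
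\end{proof}

\subsection{Invariants of $\GL_4(\F)$}

We use the standard ``no-name lemma'' in the following form.

\begin{lemma}\label{noname}
Let $E(u_1,\dots,u_n)$ be a purely transcendental extension of a field $E$. Suppose that a finite group $G$ acts on it, preserves $E$ and $E+Eu_1+\dots+Eu_n$, and acts faithfully on $E$. Then $E(u_1,\dots,u_n)^G$ is purely transcendental of degree $n$ over $E^G$.
\end{lemma}

\begin{proof}
By Galois descent, the $E$-vector space $E+\sum Eu_i$ has a basis $1,z_1,\dots,z_n$ consisting of invariant elements. Then $E(u_1,\dots,u_n)=E(z_1,\dots,z_n)$, and the fixed field is $E^G(z_1,\dots,z_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E=\F(x_{ij}:i<j)$. These six elements are the coefficients of the alternating form $Q(P+P')+Q(P)+Q(P')$, so $G$ preserves their $\F$-span. It acts nontrivially on this span, hence faithfully, as $G$ is simple. We have $L=E(x_{11},\dots,x_{44})$. By Lemma \ref{noname}, the field $L^G$ is purely transcendental of degree $4$ over $E^G$.

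Let $v_1,\dots,v_4$ be new variables on which $G$ acts by its standard representation. By Lemma \ref{noname}, the field $E(v_1,\dots,v_4)^G$ is also purely transcendental of degree $4$ over $E^G$. So
\[
F=L^G\cong E(v_1,\dots,v_4)^G .
\]
Apply Lemma \ref{noname} once more, now with base field $\F(v_1,\dots,v_4)$. It shows that the right side is purely transcendental of degree $6$ over $\F(v_1,\dots,v_4)^G$. By Dickson's theorem \cite{Dic11}, the ring $\F[v_1,\dots,v_4]^G$ is a polynomial ring in four variables. Hence $F$ is purely transcendental over $\F$.
\end{proof}

\section{Proof of Technical Results}\label{technical}

It remains to prove Theorem \ref{AS} and Propositions \ref{generate} and \ref{level}. The first two proofs use the duplication formula in the following shape. Let $a\neq0$ and $a\cdot b=0$. Grouping the terms $w$ and $w+a$ in \eqref{duplication} gives
\begin{equation}\label{dupa}
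\vartheta_{a,b}^2=4\Theta_0^2\Big(y_a+2\sum_{\{w,w+a\}}(-1)^{w\cdot b}y_wy_{w+a}\Big),
\end{equation}
where the sum runs over the seven pairs other than $\{0,a\}$. For $a=0$ we get
\begin{equation}\label{dup0}
\vartheta_{0,b}^2=\Theta_0^2\Big(1+4\sum_{w\neq0}(-1)^{w\cdot b}y_w^2\Big).
\end{equation}

\subsection{Reduction of the Schottky Form}\label{proofAS}

\begin{proof}[Proof of Theorem \ref{AS}]
First let $P=(1,0,0,0)$, as in \eqref{ri}. All congruences below are in $\cO$. By \eqref{dup0}, we have $\vartheta_{0,P}^2/\vartheta_{0,0}^2\equiv1\pmod8$. If $a\neq0$ and $a\cdot P=0$, then \eqref{dupa} gives
\[
\frac{\vartheta_{a,P}^2}{\vartheta_{a,0}^2}\equiv1+4\sum_{\substack{\{w,w+a\}\\ w\cdot P=1}}\frac{y_wy_{w+a}}{y_a}\pmod 8 .
\]
Each pair $\{w,w'\}$ with $w\cdot P=w'\cdot P=1$ occurs here for exactly one $a$, namely $a=w+w'$. Multiplying over all $a$ with $a\cdot P=0$, we obtain
\[
\Big(\frac{r_2}{r_1}\Big)^2\equiv1+4\sum_{\substack{\{w,w'\}\\ w\cdot P=w'\cdot P=1}}\frac{y_wy_{w'}}{y_{w+w'}}\pmod 8 .
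\]
In particular, $r_2/r_1=1+2\rho$ for some $\rho\in\cO$. Since $(1+2\rho)^2=1+4(\rho^2+\rho)$, the last congruence gives
\begin{equation}\label{rho}
(\bar\rho^2+\bar\rho)^2=Z_P .
\end{equation}

By \eqref{dupa} and \eqref{dup0}, the elements $2^{-14}r_1^2$ and $2^{-16}r_3^2$ are units of $\cO$, with reductions $\Pi/N_P$ and $N_P$. Hence $r_3/r_1=2u$, where $u$ is a unit and $\bar u^2=N_P^2/\Pi$. Now
\[
J=(r_1-r_2-r_3)^2-4r_2r_3=4r_1^2\big((\rho+u)^2-2u(1+2\rho)\big).
\]
So $2^{-16}J\in\cO$, which means that $2^{-16}J$ has integer coefficients. Its reduction is
\[
N_0=\frac{\Pi}{N_P}\Big(\bar\rho^2+\frac{N_P^2}{\Pi}\Big).
\]
This says that $\bar\rho^2=R_P$, and \eqref{rho} becomes $R_P^2+R_P=Z_P$.

The group $\GL_4(\Z)$ fixes $\Pi$, and it fixes $N_0$ by Theorem \ref{schottky}. It permutes the pairs $(N_P,Z_P)$ with $P\neq0$ transitively. So the equation holds for all nonzero $P$. For $P=0$, both sides vanish.
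\end{proof}

\subsection{Lifting Theta Constants to Witt Vectors}\label{proofgenerate}

\begin{proof}[Proof of Proposition \ref{generate}]
Let $E\subset\Omega$ be the perfect closure of $\F(\theta_w:w\neq0)$. The completion of $\cO$ is a complete discrete valuation ring with uniformizer $2$ and perfect residue field $\Omega$. So it is the ring of Witt vectors $W(\Omega)$, and $\phi$ extends to its Frobenius automorphism \cite[II, \S\S5--6]{Ser79}. The subring $W(E)$ is closed and stable under $\phi^{-1}$.

We claim that every $y_a$ lies in $W(E)$. We have $\phi^{-1}(y_a)=\vartheta_{a,0}/(2\vartheta_{0,0})$. Squaring this and using \eqref{dupa} and \eqref{dup0}, we find
\begin{equation}\label{fixedpoint}
y_a=\phi^{-1}(y_a)^2\Big(1+4\sum_{w\neq0}y_w^2\Big)-2\sum_{\{w,w+a\}}y_wy_{w+a}.
\end{equation}
Suppose that, for some $m\ge1$, there are $z_w\in W(E)$ with $y_w\equiv z_w\pmod{2^m}$ for all $w\ne0$. This holds for $m=1$, since $\theta_w\in E$. Then
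\[
\phi^{-1}(y_a)^2\equiv\phi^{-1}(z_a)^2\pmod{2^{m+1}}.
\]
So replacing each $y_w$ by $z_w$ on the right side of \eqref{fixedpoint} gives an element of $W(E)$ which is congruent to $y_a$ modulo $2^{m+1}$. The claim follows by induction on $m$, because $W(E)$ is closed.

By \eqref{inQy}, we now have $\cF\subset W(E)[1/2]$. Hence $\cF\cap\cO\subset W(E)$, and so $F\subset E$.
\end{proof}

\subsection{From Level Four to Level One}\label{prooflevel}

Let $\widehat{\cF}$ be the closure of $\cF$ in the completion of $\cK$. It is a complete discretely valued field with residue field $F$. The next lemma reflects the existence of the canonical subgroup of an ordinary abelian variety. We prove it directly, in the manner of Kronecker's congruence.

\begin{lemma}\label{frobenius}
We have $\phi(\widehat{\cF})\subset\widehat{\cF}$.
\end{lemma}

\begin{proof}
The integral symplectic similitudes with multiplier $2$ form finitely many cosets $\Gamma\mu$, and $\Gamma$ permutes these by right multiplication. Each coset has a representative
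\[
\mu=\begin{pmatrix}2D^{-t}&B\\0&D\end{pmatrix},\qquad \mu\tau=2D^{-t}\tau D^{-1}+BD^{-1},
\]
and $2BD^{-1}$ is integral and symmetric (see \cite[Chapter IV]{Fre83}). For half-integral $T$ we therefore have
\begin{equation}\label{hecke}
e\big(\tr (T\cdot\mu\tau)\big)=\pm\, e\big(\tr (2D^{-1}TD^{-t}\tau)\big).
\end{equation}
So for $h\in\cF$, the function $h_\mu(\tau)=h(\mu\tau)$ lies in $\cK$. Exactly one coset has $|\det D|=1$, namely that of $\diag(2,1)$. For this coset, $h_\mu=\phi(h)$.

Let $f$ be the quotient of $2^{-16}J$ by the square of the degree $4$ theta series of the lattice $E_8$. The latter series has weight $4$ and constant term $1$, so $f\in\cF\cap\cR(\Z)$. Since $J$ is a cusp form, $f$ involves only positive definite half-integral $T$. By Lemma \ref{leading}(c), we have $\bar f\neq0$. Let $\delta>0$ be the least value of $\det T$ among the terms of $\bar f$. By \eqref{hecke}, the corresponding number for $\bar f_\mu$ is $16\delta/(\det D)^2$. Hence $\bar f_\mu\neq\overline{\phi(f)}$ whenever $|\det D|\neq1$.

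For $h\in\cF$, consider the polynomials
\[
\Phi(X)=\prod_\mu(X-f_\mu),\qquad \Psi(X)=\sum_\mu h_\mu\prod_{\mu'\neq\mu}(X-f_{\mu'}).
\]
Their coefficients are $\Gamma$-invariant and lie in $\cK$. By Proposition \ref{functionfield} and Lemma \ref{descent}, they lie in $\cF$. Those of $\Phi$ also lie in $\cO$. We have just seen that $\overline{\phi(f)}=\bar f^{\,2}\in F$ is a simple root of $\bar\Phi$. By Hensel's lemma, $\Phi$ has a root in $\widehat{\cF}$ with this reduction, and that root can only be $\phi(f)$. Therefore
\[
\phi(h)=\frac{\Psi(\phi(f))}{\Phi'(\phi(f))}\in\widehat{\cF}.
\]
The lemma follows, since $\phi$ is continuous.
\end{proof}

\begin{proof}[Proof of Proposition \ref{level}]
Let $\cF'\subset\cK$ be the field generated by $\cF$ and $\phi^2(\cF)$. By Lemma \ref{frobenius}, we have $\cF'\subset\widehat{\cF}$.

The modular functions for the principal congruence subgroup $\Gamma(4)$ form a Galois extension of $\C\cF$, with group $\Gamma/{\pm}\Gamma(4)$. The intermediate field $\C\cF'$ is fixed by $\Gamma_0(4)$. Conversely, suppose that $\gamma\in\Gamma$ fixes $h(4\tau)$ for all $h\in\cF$. Then $4\gamma(\tau)$ and $4\tau$ are $\Gamma$-equivalent for general $\tau$. As $\Gamma$ is countable, there is one $\gamma'\in\Gamma$ such that $4\gamma(\tau)=\gamma'(4\tau)$ for all $\tau$. So
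\[
\diag(4,1)\,\gamma\,\diag(4,1)^{-1}=\pm\gamma'
\]
is integral, which means that $\gamma\in\Gamma_0(4)$. By Galois theory, $\C\cF'$ is the field of all modular functions for $\Gamma_0(4)$.

Now let $f\in\cO$ be such a function. By Lemma \ref{descent}, we have $f\in\cF'\subset\widehat{\cF}$. Hence $\bar f\in F$.
\end{proof}

This completes the proofs of Theorems \ref{main} and \ref{field}.

\end{document}
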